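\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\xx}[1]{x^{\{#1\}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

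\begin{document}

\title{Purity for prismatic $F$-crystals via structure equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14F30. Secondary: 11F80, 13A35}
\keywords{Prismatic $F$-crystals, crystalline local systems, purity}

\begin{abstract}
For a regular $p$-adic formal scheme $X$ of mixed characteristic and an integer $h\ge 0$, we determine the points across which all prismatic $F$-crystals of height at most $h$ extend as vector bundles. The answer is a condition of Fedder type on the local equation of the special fiber. For $X$ smooth of positive relative dimension over a base of ramification index $e$, we deduce that, locally on $X$, the crystalline $\Z_p$-local systems with Hodge--Tate weights in $[0,h]$ all come from locally free $F$-crystals if and only if $eh\le p-1$.
\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

Fix a prime $p$ and a complete discretely valued field $K$ of characteristic zero whose residue field $k$ is perfect of characteristic $p$. Put $W:=W(k)$, and write $e$ for the absolute ramification index of $K$. By work of Kisin \cite{Kisin} and of Bhatt and Scholze \cite{BS2}, a lattice in a crystalline Galois representation of $K$ is the same thing as a prismatic $F$-crystal in vector bundles on $\Spf\cO_K$. For a smooth $p$-adic formal scheme $X$ over $\cO_K$, the corresponding theorem of Guo and Reinecke \cite{GR} and of Du, Liu, Moon and Shimizu \cite{DLMS} takes a weaker form. A crystalline $\Z_p$-local system on the generic fiber of $X$ assigns to a prism $(A,I)$ over $X$ only a vector bundle on $\Spec A\smallsetminus V(p,I)$. One would like to know when these bundles extend to all of $\Spec A$.

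In Hodge--Tate weights $0$ and $1$, this is a form of the purity problem for $p$-divisible groups. Raynaud and Gabber found a $p$-divisible group on the punctured spectrum of a regular local ring that does not extend (see \cite{dJO}). Vasiu and Zink \cite{VZ} proved that this cannot happen over $W[\![s_1,s_2]\!]/(p-f)$ when $f\notin(p,s_1^p,s_2^p,s_1^{p-1}s_2^{p-1})$. They also gave further counterexamples, among them one over $\cO_K[\![s]\!]$ whenever $e\ge p$. Additional positive results are due to Gabber and Vasiu \cite{GV}.

In higher weights $[0,h]$, local freeness results are available within the classical range $eh<p-1$ of integral $p$-adic Hodge theory; see \cite{DLMS}, \cite{IKY}, and also \cite{LM} for $h=1$. In the other direction, the example of Vasiu and Zink is used in \cite{DLMS} to produce a crystalline local system whose $F$-crystal is not a vector bundle. The counterexamples that we know of in the literature all rest on $p$-divisible groups, and so require $e\ge p$. In particular, they say nothing about unramified $K$. The obstacle is that a Frobenius module of height $h>1$ need not underlie a crystal: Griffiths transversality imposes differential equations on its Frobenius matrix.

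We solve the problem in all weights, for all primes, and over regular bases. Some definitions are needed for the statement.

Throughout, $X$ is a regular $p$-adic formal scheme, flat over $W$. We assume that it is either topologically of finite type over $W$, or the $p$-adic formal spectrum of a complete regular local ring with residue field $k$. Let $X_0$ be its reduction modulo $p$, and $X_\Delta$ its absolute prismatic site. Fix a closed subset $Z\subseteq X_0$. For $(A,I)$ in $X_\Delta$, let $U_A\subseteq\Spec A$ be the complement of the preimage of $Z$ in $\Spec A/(p,I)$. This open set is its own preimage under the Frobenius $\varphi$.

An \emph{$F$-crystal of height at most $h$ away from $Z$} consists of vector bundles $\cE(A)$ on the $U_A$ and maps $F:\varphi^*\cE(A)\to\cE(A)$, compatible with base change, such that $F$ is injective with cokernel killed by $I^h$. We write $\Vect^{\varphi,h}(X,Z)$ for the resulting category. For $Z=\emptyset$ these are the usual $F$-crystals in vector bundles, and we write $\Vect^{\varphi,h}(X)$. For $Z=X_0$ they are the analytic $F$-crystals of \cite{GR} of height at most $h$.

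\begin{definition}\label{def:critical}
Let $z\in X_0$, and write $\widehat{\cO}_{X_0,z}=S/(f)$, where $(S,\fm)$ is a complete regular local ring of characteristic $p$ and $f\ne0$. We call $z$ \emph{$h$-critical} if $\dim S\ge2$ and
\[
f^h\,\fm\subseteq\fm^{[p]},
\]
where $\fm^{[p]}$ is the ideal generated by the $p$-th powers of the elements of $\fm$.
\end{definition}

The condition does not depend on the presentation (\S\ref{sec:critical}). We call $X$ \emph{small} if it has a chart in the sense of Definition \ref{def:chart}. Complete regular local rings are small, and in the finite type case the small opens form a basis of the topology.

\begin{theorem}\label{Main}
Let $h\ge0$, let $Z\subseteq X_0$ be closed, and consider the restriction functor
\[
\Vect^{\varphi,h}(X)\longrightarrow\Vect^{\varphi,h}(X,Z).
\]
\begin{enumerate}
\item If no point of $Z$ is $h$-critical, this functor is an equivalence.
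\item If $X$ is small and some point of $Z$ is $h$-critical, it is not essentially surjective.
\end{enumerate}
\end{theorem}

In the smooth case we can also prescribe the locus where local freeness fails. We normalize Hodge--Tate weights so that $\Z_p(-1)$ has weight $1$.

\begin{corollary}\label{MainSmooth}
Assume that $X$ is smooth over $\cO_K$.
\begin{enumerate}
\item If $eh\le p-1$, then every crystalline $\Z_p$-local system on the generic fiber of $X$ with Hodge--Tate weights in $[0,h]$ comes from an $F$-crystal in vector bundles on $X$.
\item Suppose that $eh\ge p$ and that $X$ is affine and \'etale over a formal affine space over $\cO_K$. Let $Z\subseteq X_0$ be any nowhere dense closed subset. Then there is a crystalline $\Z_p$-local system with Hodge--Tate weights in $[0,h]$ whose analytic $F$-crystal extends as a vector bundle away from $Z$, and across no point of $Z$.
\end{enumerate}
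\end{corollary}

Thus for unramified $K$, local freeness holds in weights $[0,p-1]$ and fails in weights $[0,p]$, already on the formal affine line. In general, the first height at which purity fails at $z$ is within $1$ of $p$ times the $F$-pure threshold of $f$ (Remark \ref{rem:fpt}). For $h=1$ and $\dim S=2$, being noncritical is exactly the hypothesis of Vasiu and Zink, and we claim no novelty in height one. Some restriction on $X$ is to be expected in the negative statements, since a proper $X$ may carry very few local systems.

The two halves of Theorem \ref{Main} are proved by different means. Part (1) is short. It combines a known argument on annihilators of Frobenius modules of finite length (see \cite{LL}, and compare \cite{VZ}) with the computation behind Fedder's criterion \cite{Fedder}.

Part (2) is the substance of the paper, and depends on a method for writing down $F$-crystals of height up to $p$. We show in Theorem \ref{thm:structure} that an $F$-crystal can be presented by equations
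\[
F(v_i)=E^{h_i}e_{i,0},
\]
where $E$ generates the ideal of a prism covering $X$. The vectors $v_i$ are arbitrary, subject only to the open condition that their derivatives of orders at most $h_i$ form a basis. The descent datum is found by iterating Frobenius, which turns a congruence modulo $g$ into one modulo $E\varphi(g)$. Maps out of such a crystal can be checked on the equations. At a critical point, this lets us construct a map to the unit object whose image is the ideal of the point, and the kernel of that map does not extend. The equations are modeled on the structure equations of displays \cite{Zink}. The iteration is a form of Dwork's trick, close in spirit to the Higgs--de Rham flows of \cite{LSZ}.

\section{Ring-theoretic preliminaries}\label{sec:rings}

We use the language of $\delta$-rings and prisms from \cite{BS1}. Thus $\varphi(a)=a^p+p\delta(a)$ and $\delta(ab)=a^p\delta(b)+\delta(a)\varphi(b)$.

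\begin{definition}\label{def:chart}
A \emph{chart} for $X$ is a $p$-torsion free noetherian $\delta$-ring $A$ with elements $E,t_1,\dots,t_d$ and an identification $X=\Spf A/(E)$, such that:
\begin{enumerate}
\item $A$ is $(p,E)$-adically complete, $\delta(E)$ is a unit, and $E$ is a nonzerodivisor modulo $p$;
\item $A/(p)$ is regular with $p$-basis $t_1,\dots,t_d$, and $\varphi(t_j)=t_j^p$ for all $j$.
\end{enumerate}
\end{definition}

For a chart, $(A,(E))$ is a bounded prism, $A$ is regular, and $\varphi:A\to A$ is finite free. The rings $A/(E^n)$ are $p$-torsion free.

\begin{lemma}\label{lem:charts}
The formal spectrum of a complete regular local ring as in \S\ref{Intro} is small. If $X$ is topologically of finite type over $W$, its small opens form a basis of its topology.
\end{lemma}

\begin{proof}
In the first case, a regular system of parameters presents the ring as $W[\![t_1,\dots,t_d]\!]/(E)$ with $E\equiv p \bmod (t_1,\dots,t_d)$, and this is a chart.

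In the second case, let $z$ be a closed point. Choose functions $t_1,\dots,t_d$ near $z$ that form a regular system of parameters at $z$. They define a map to formal affine $d$-space over $W$ that is unramified at $z$. Near $z$, this map factors as a closed immersion into an \'etale affine $\Spf P$ (apply \cite[18.4.7]{EGA} modulo $p$, and lift). By regularity, $X$ is cut out near $z$ by one equation $E$. Give $P$ the Frobenius lift with $\varphi(t_j)=t_j^p$. The local ring of $P/(t_1,\dots,t_d)$ at $z$ is $W(k(z))$, and $E$ generates its maximal ideal. Hence $\delta(E)$ is a unit at $z$. After shrinking $\Spf P$, its $(p,E)$-adic completion is a chart.
\end{proof}

For the rest of this section we fix a chart $A$. Because the $t_j$ form a $p$-basis, $\Z[t]\to A$ is formally \'etale modulo every power of $p$ (cf. \cite[\S1.1]{deJong}). So for $(A',I')$ in $X_\Delta$, giving a map of prisms $A\to A'$ over $X$ amounts to lifting the images of the $t_j$ in $A'/I'$ to elements of $A'$ killed by $\delta$. If $t_j'\in A'$ are arbitrary lifts, the coproduct of $A'$ and $A$ is therefore the prismatic envelope
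\[
A'[s_1,\dots,s_d]\Bigl\{\frac{s_1-t_1'}{I'},\dots,\frac{s_d-t_d'}{I'}\Bigr\}^{\wedge},\qquad\delta(s_j)=0 .
\]
By \cite[Proposition 3.13]{BS1}, it is a flat cover of $A'$ and its formation commutes with base change. In particular, $A$ covers the final object of the topos of $X_\Delta$.

Let $B$ and $B'$ be the coproducts of two and of three copies of $A$. We view both as $A$-algebras through the first factor. We write $\iota_2:A\to B$ for the second factor, $\Delta:B\to A$ for the codiagonal, and $b\mapsto b_{12},b_{13},b_{23}$ for the three maps $B\to B'$. In $B$, put
\[
y_j:=\iota_2(t_j)-t_j,\qquad x_j:=y_j/E,\qquad\chi:=\iota_2(E)/E\in B^\times .
\]
For $a\in\N^d$, write $|a|:=\sum_j a_j$. If $a_j=\sum_n a_{jn}p^n$ are the base $p$ expansions of its entries, set
\[
\xx a:=\prod_{j,n}\delta^n(x_j)^{a_{jn}} .
\]
We call $a$ \emph{reduced} if all $a_j<p$, in which case $\xx a=x^a$. Let $\epsilon_1,\dots,\epsilon_d$ be the unit vectors. The only nonreduced $a$ with $|a|\le p$ are the $p\epsilon_j$, and $\xx{p\epsilon_j}=\delta(x_j)$.

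The next lemma is standard (cf. \cite{Tian}), and we include its short proof.

\begin{lemma}\label{lem:basis}
Each $b\in B$ has a unique expansion $b=\sum_a b_a\xx a$ with $b_a\in A$ tending to $0$ $(p,E)$-adically, and $b_0=\Delta(b)$. Likewise, the elements $\xx a_{23}$ form a topological basis of $B'$ over $B$, where $B$ acts through $b\mapsto b_{12}$.
\end{lemma}

\begin{proof}
Since $B$ is complete and completely flat over $A$, it is enough to show that the $\xx a$ form a basis modulo $(p,E)$. The ring $B/(p,E)$ is the quotient of the free $\delta$-ring $A\{x_1,\dots,x_d\}$ by $p$, $E$ and the elements $\delta^{n+1}(t_j+Ex_j)$ for $n\ge0$.

Drop the index $j$. By induction,
\[
\delta^n(t+Ex)=\varphi^n(E)\delta^n(x)+g_n\quad\text{with}\quad g_n\in A[x,\dots,\delta^{n-1}(x)] .
\]
Applying $\delta$ once more gives
\[
\delta^{n+1}(t+Ex)\equiv\varphi^n(\delta(E))\,\delta^n(x)^p+\delta(g_n)\bmod(p,E).
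\]
Modulo $p$, the polynomial $\delta(g_n)$ has degree at most $1$ in $\delta^n(x)$. So, up to a unit, the $n$-th relation is monic of degree $p$ in $\delta^n(x)$, with coefficients involving only the earlier variables. This proves the claim about the basis.

The map $\Delta$ kills every $\delta^n(x_j)$, so $b_0=\Delta(b)$. The last assertion follows by base change along $\iota_2$.
\end{proof}

As $A$ is noetherian, it follows that $B$ and $B'$ are flat over $A$. Moreover, divisibility by an element $g\in A$ can be tested on coefficients, by the Artin--Rees lemma, so $gB$ and $gB'$ are closed. For $n\ge1$ define
\[
E_n:=E\,\varphi(E)\cdots\varphi^{n-1}(E)\in(p,E)^n,\qquad\text{so that}\qquad E_{n+1}=E\varphi(E_n).
\]
The ideal generated by $\varphi(E_n)$ in $B$ or $B'$ is the same for each of the structure maps from $A$.

\begin{lemma}\label{lem:glue}
For $i\ge1$, the element $\varphi^i(E)$ is congruent modulo $E$ to $p$ times a unit. Let $D$ be one of $A,B,B'$. If an element of $ED$ vanishes in $(D/\varphi(E_n))[1/E]$, then it lies in $E_{n+1}D$.
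\end{lemma}

\begin{proof}
The first assertion follows by induction from $\varphi^{i+1}(E)=\varphi^i(E)^p+p\varphi^i(\delta(E))$. Hence $E,\varphi(E_n)$ is a regular sequence in the Jacobson radical of $A$, and it remains regular in the other order. By flatness, $E$ is a nonzerodivisor on $D/\varphi(E_n)$. This gives the second assertion.
\end{proof}

Our construction rests on the fact that Frobenius maps $B$ into a much smaller subring. Set
\[
C:=\Bigl\{\,b\in B\ :\ b_a\in E^{\min(|a|,\,p+1)}A\ \text{ for all }a\,\Bigr\}.
\]

\begin{lemma}\label{lem:C}
The set $C$ is a subring of $B$ containing $A$, $\iota_2(A)$ and $\varphi(B)$.
\end{lemma}

\begin{proof}
Put $\xi_j:=E^p\delta(x_j)$. We have
\[
\delta(y_j)=\sum_{0<i<p}\tfrac1p\tbinom pi\,t_j^{p-i}y_j^i\in EB .
\]
Applying $\delta$ to $y_j=Ex_j$ gives
\begin{equation}\label{eq:phix}
\varphi(x_j)=\delta(E)^{-1}\bigl(\delta(y_j)-\xi_j\bigr)\in EB .
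\end{equation}
Since $y_j^p=E^p(\varphi(x_j)-p\delta(x_j))$, we deduce
\begin{equation}\label{eq:yp}
y_j^p\equiv-p\,\xi_j\bmod E^{p+1}B .
\end{equation}

Let $C_0$ be the subring $A[y_1,\dots,y_d]+E^{p+1}B$. By \eqref{eq:yp}, we have $C=C_0+\sum_jA\xi_j$ and $pC\subseteq C_0$. Also $B/C$ is $p$-torsion free, since the rings $A/(E^n)$ are. Therefore
\[
C=\{b\in B\ :\ p^nb\in C_0\text{ for some }n\},
\]
and $C$ is a subring. It is closed by its definition.

By formal \'etaleness, the identity of $A$ lifts to a map from $A$ to the truncated polynomial ring $A[y]/(y)^{p+1}$ sending $t_j$ to $t_j+y_j$. By uniqueness of lifts, its composite with the map to $B/E^{p+1}B$ is $\iota_2$. Thus $\iota_2(A)\subseteq C_0$.

Finally, let $\Sigma$ be the multiplicative set generated by $p$ and the $\varphi^i(E)$ with $i\ge1$. Both $\Sigma$ and $A[y]$ are stable under $\varphi$. So the elements $b\in B$ with $\sigma b\in A[y]$ for some $\sigma\in\Sigma$ form a $\delta$-subring. By Lemma \ref{lem:glue}, each $\sigma\in\Sigma$ divides a power of $p$ in $A/(E^{p+1})$, so this $\delta$-subring lies in $C$. It contains $\varphi(x_j)=\varphi(y_j)/\varphi(E)$, and hence every $\varphi(\delta^n(x_j))$. Since the $\delta^n(x_j)$ generate $B$ topologically over $A$, we conclude that $\varphi(B)\subseteq C$.
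\end{proof}

In height $p$ we will need one coefficient explicitly.

\begin{lemma}\label{lem:coefficient}
Let $b:=\varphi(\chi^{-1}x_l)$. Modulo $(p,E)$, the element $E^{-p}b_{p\epsilon_j}$ equals $-\delta(E)^{-1}$ if $j=l$, and $0$ otherwise.
\end{lemma}

\begin{proof}
Consider the $A$-linear map $C\to A/(p,E)$ given by $c\mapsto E^{-p}c_{p\epsilon_j}$. It kills $C_0$ by \eqref{eq:yp}. It sends $\xi_l$ to $1$ if $j=l$, and to $0$ otherwise.

The element $c:=\varphi(\chi^{-1})$ lies in $C$ and has $\Delta(c)=1$, so $c\equiv1\bmod EB$. Thus $c\,\xi_l\equiv\xi_l\bmod E^{p+1}B$. Also $c\,\delta(y_l)\in C_0$, because each $\xi_i\delta(y_l)$ lies in $E^{p+1}B$. Now apply \eqref{eq:phix}.
\end{proof}

Using Lemma \ref{lem:basis}, define $\gamma_{ca}\in B$ by
\begin{equation}\label{eq:gamma}
\xx c_{13}=\sum_a(\gamma_{ca})_{12}\,\xx a_{23}.
\end{equation}
For $0\le h\le p$, let $\Gamma_h$ be the square matrix $(\gamma_{ca})_{|c|,|a|\le h}$, with rows indexed by $c$. Note that $\Delta(\Gamma_h)=1$. We call an invertible matrix $Y$ over $B$ a \emph{cocycle} if $Y_{13}=Y_{12}Y_{23}$, and a \emph{cocycle modulo $g$} if this holds modulo $gB'$. For example, $\chi$ is a cocycle.

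\begin{lemma}\label{lem:Gamma}
For $0\le h\le p$, the matrix $\Gamma_h$ is a cocycle modulo $E$.
\end{lemma}

\begin{proof}
For each of the variables $x=x_j$ we have
\begin{equation}\label{eq:x13}
x_{13}=x_{12}+\chi_{12}\,x_{23}.
\end{equation}
Applying $\delta$ and using \eqref{eq:phix} gives
\[
\delta(x)_{13}\equiv\delta(x)_{12}+\chi_{12}^p\,\delta(x)_{23}-\sum_{0<i<p}\tfrac1p\tbinom pi\,x_{12}^{p-i}(\chi_{12}x_{23})^i\bmod E .
\]
So for $|c|\le p$ we have, modulo $E$, that $\gamma_{cc}\equiv\chi^{|c|}$ and that $\gamma_{ca}\equiv0$ unless $a\le c$ entrywise. In particular, $\Gamma_h$ is invertible.

Expanding $\xx c_{14}$ in two ways in the coproduct of four copies of $A$ yields
\[
(\gamma_{ca})_{13}=\sum_b(\gamma_{cb})_{12}(\gamma_{ba})_{23}.
\]
When $|c|\le h$, the terms with $|b|>h$ vanish modulo $E$, and the lemma follows.
\end{proof}

\section{$F$-crystals and structure equations}\label{sec:structure}

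We continue to fix a chart $A$ for $X$. We first record how to describe $F$-crystals in terms of $A$.

\begin{lemma}\label{lem:descent}
Evaluation at $A$ is a fully faithful functor from $\Vect^{\varphi,h}(X,Z)$ to the category of pairs $(\cE(A),F)$ on $U_A$ of height at most $h$ equipped with a compatible descent datum over $U_B$. It is an equivalence when $Z=\emptyset$.
\end{lemma}

\begin{proof}
Let $A'\to A''$ be a cover in $X_\Delta$ with self-coproduct $A'''$. The sheaf sequence $0\to A'\to A''\to A'''$ is exact, and it stays exact after tensoring with a vector bundle on $U_{A'}$. So morphisms between two of our crystals form a sheaf on $X_\Delta$. Since $A$ covers the final object, this gives full faithfulness. The last assertion is descent for vector bundles on the prismatic site \cite[Proposition 2.7]{BS2}.
\end{proof}

In particular, an object $\cM$ of $\Vect^{\varphi,h}(X)$ with $\cM(A)=A^r$ is a pair $(F,Y)$. Here $F\in M_r(A)$ is invertible over $A[1/E]$ with $E^hF^{-1}\in M_r(A)$, and $Y$ is a cocycle such that
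\begin{equation}\label{eq:compat}
F\,\varphi(Y)=Y\,\iota_2(F).
\end{equation}
A morphism from $\cM$ to the unit object $\cO_\Delta$ is a row vector $\psi$ over $A$ with
\begin{equation}\label{eq:morphism}
\psi F=\varphi(\psi)\qquad\text{and}\qquad\psi Y=\iota_2(\psi).
\end{equation}

For any $Y\in M_r(B)$ and any column vector $v\in A^r$, define vectors $D_a^Y(v)\in A^r$ by
\[
\varphi(Y)\,\iota_2(v)=\sum_a\xx a\,D_a^Y(v).
\]
When $r=1$ and $Y=1$ we simply write $D_a$. Lemma \ref{lem:C} gives
\begin{equation}\label{eq:divisible}
D_a^Y(v)\in E^{\min(|a|,\,p+1)}A^r .
\end{equation}

\begin{example}
For $g\in A$ and $|a|<p$, Taylor's formula gives
\[
D_a(g)\equiv \frac{E^{|a|}}{a!}\,\frac{\partial^{|a|}g}{\partial t^a}\bmod E^p .
\]
One should thus think of $E^{-|a|}D_a^Y(v)$ as the $a$-th derivative of a section $v$ of $\varphi^*\cM$. Suppose that $(F,Y)$ is an $F$-crystal and that $Fv$ is divisible by $E^h$. By \eqref{eq:compat}, each $FD_a^Y(v)$ is then divisible by $E^h$. So for $|a|\le h\le p$, the image under $F$ of the $a$-th derivative of $v$ is divisible by $E^{h-|a|}$. This is Griffiths transversality, and the following definition is arranged so that it imposes no further condition.
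\end{example}

Let $I$ be a finite set, and choose integers $0\le h_i\le p$ for $i\in I$. Let $A^r$ be the free module with basis
\[
e_{i,a}\qquad(i\in I,\ a\in\N^d,\ |a|\le h_i),
\]
and let $H$ be the block diagonal matrix with blocks $\chi^{-h_i}\Gamma_{h_i}$. By Lemma \ref{lem:Gamma}, $H$ is a cocycle modulo $E$.

\begin{definition}\label{def:nondeg}
Let $(v_i)_{i\in I}$ be vectors in $A^r$. For $Y\in M_r(B)$, let $P_Y\in M_r(A)$ be the matrix with columns
\[
P_Y\,e_{i,a}:=E^{-|a|}D_a^Y(v_i).
\]
The family $(v_i)$ is \emph{nondegenerate} if $P_H$ is invertible.
\end{definition}

\begin{theorem}\label{thm:structure}
Let $(v_i)$ be nondegenerate. Then there is an $F$-crystal $\cM=(F,Y)$ of height at most $\max_ih_i$ such that $Y\equiv H\bmod E$ and
\begin{equation}\label{eq:structure}
F\,D_a^Y(v_i)=E^{h_i}e_{i,a}\qquad(i\in I,\ |a|\le h_i).
\end{equation}
In particular, $Fv_i=E^{h_i}e_{i,0}$.
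\end{theorem}

The proof uses two lemmas. The first says that the effect of a cocycle on derivatives is given by universal formulas.

\begin{lemma}\label{lem:universal}
Let $Y$ be a cocycle modulo $E_n$. For all $v\in A^r$ and all $a$,
\[
\varphi(Y)\,\iota_2\bigl(D_a^Y(v)\bigr)\equiv\sum_c\gamma_{ca}\,D_c^Y(v)\bmod\varphi(E_n).
\]
If $Y$ is a cocycle, the two sides are equal.
\end{lemma}

\begin{proof}
The matrix $\varphi(Y)$ is a cocycle modulo $\varphi(E_n)$. So in $B'$, modulo $\varphi(E_n)$,
\begin{align*}
\sum_c\xx c_{13}\,D_c^Y(v)=\bigl(\varphi(Y)\iota_2(v)\bigr)_{13}
&\equiv\varphi(Y)_{12}\bigl(\varphi(Y)\iota_2(v)\bigr)_{23}\\
&=\sum_a\xx a_{23}\,\bigl(\varphi(Y)\,\iota_2(D_a^Y(v))\bigr)_{12}.
\end{align*}
Substitute \eqref{eq:gamma} and compare the coefficients of $\xx a_{23}$.
\end{proof}

Assume from now on that $(v_i)$ is nondegenerate. If $Y-Y'=gQ$ with $g\in A$ and $Q\in M_r(B)$, then $D_c^Y-D_c^{Y'}=\varphi(g)D_c^Q$. Applying \eqref{eq:divisible} to $Q$, we get
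\begin{equation}\label{eq:lipschitz}
E^{-n}D_c^Y(v)\equiv E^{-n}D_c^{Y'}(v)\bmod\varphi(g)\qquad\text{for }0\le n\le\min(|c|,p+1).
\end{equation}
In particular $P_Y\equiv P_{Y'}\bmod\varphi(g)$. Hence $P_Y$ is invertible for every $Y$ in the set $\mathcal Y:=H+E\,M_r(B)$. For such $Y$, put
\[
F_Y:=\diag\bigl(E^{h_i-|a|}\bigr)\,P_Y^{-1},
\]
so that \eqref{eq:structure} holds for the pair $(F_Y,Y)$. Define a matrix $T(Y)$ by
\begin{equation}\label{eq:T}
T(Y)\,e_{i,a}:=(\chi E)^{-h_i}\sum_c\gamma_{ca}\,F_Y\,D_c^Y(v_i).
\end{equation}

\begin{lemma}\label{lem:contraction}
The map $T$ sends $\mathcal Y$ to itself. If $Y,Y'\in\mathcal Y$ are congruent modulo $g\in A$, then $T(Y)\equiv T(Y')\bmod E\varphi(g)$. Consequently $T$ has a fixed point in $\mathcal Y$.
\end{lemma}

\begin{proof}
By \eqref{eq:structure}, the terms of \eqref{eq:T} with $|c|\le h_i$ add up to $He_{i,a}$. Thus
\[
T(Y)\,e_{i,a}=He_{i,a}+E\,\chi^{-h_i}\sum_{|c|>h_i}\gamma_{ca}\,F_Y\bigl(E^{-h_i-1}D_c^Y(v_i)\bigr).
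\]
Since $h_i+1\le p+1$, the vectors in parentheses lie in $A^r$ by \eqref{eq:divisible}. They tend to $0$ by the Artin--Rees lemma. So $T(Y)\in\mathcal Y$.

If $Y\equiv Y'\bmod g$, then by \eqref{eq:lipschitz} these vectors and the matrix $F_Y$ change by multiples of $\varphi(g)$ when $Y$ is replaced by $Y'$. This gives the second assertion.

By induction, $T^n(H)\equiv T^{n-1}(H)\bmod E_n$. So the $T^n(H)$ converge to some $Y\in\mathcal Y$ with $Y\equiv T^{n-1}(H)\bmod E_n$. Then $T(Y)\equiv T^n(H)\equiv Y\bmod E_{n+1}$ for all $n$, and $T(Y)=Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Let $Y$ be a fixed point of $T$, and put $F:=F_Y$. The bound on the height is clear from the definition of $F_Y$. It remains to prove that $Y$ is a cocycle and that \eqref{eq:compat} holds. By \eqref{eq:structure}, the equation $T(Y)=Y$ says that
\begin{equation}\label{eq:fixed}
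Y\,\iota_2(F)\,\iota_2\bigl(D_a^Y(v_i)\bigr)=F\sum_c\gamma_{ca}\,D_c^Y(v_i)\qquad(|a|\le h_i).
\end{equation}

We show by induction that $Y$ is a cocycle modulo $E_n$ for all $n$. For $n=1$ this holds because $Y\equiv H\bmod E$. Assume it for $n$. By Lemma \ref{lem:universal}, the right side of \eqref{eq:fixed} is congruent modulo $\varphi(E_n)$ to $F\varphi(Y)\,\iota_2(D_a^Y(v_i))$. The vectors $\iota_2(D_a^Y(v_i))$ with $|a|\le h_i$ form a basis of $B[1/E]^r$. Hence
\begin{equation}\label{eq:twist}
Y=F\,\varphi(Y)\,\iota_2(F)^{-1}\qquad\text{over }(B/\varphi(E_n))[1/E].
\end{equation}
Now $\varphi(Y)$ is a cocycle modulo $\varphi(E_n)$, and the right side of \eqref{eq:twist} is obtained from it by a change of basis. So $Y_{13}-Y_{12}Y_{23}$ vanishes over $(B'/\varphi(E_n))[1/E]$. It is also divisible by $E$. By Lemma \ref{lem:glue} it is divisible by $E_{n+1}$, which completes the induction.

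Thus $Y$ is a cocycle. Lemma \ref{lem:universal} now holds with equality, and the same computation gives \eqref{eq:compat}. Finally, a cocycle has $\Delta(Y)=1$, so $D_0^Y(v_i)=v_i$.
\end{proof}

We next show that maps from $\cM$ to the unit object can be specified on the vectors $e_{i,0}$. Given elements $g_i\in A$ for $i\in I$, define a row vector $\psi$ by
\begin{equation}\label{eq:psi}
\psi\,e_{i,a}:=E^{-h_i}D_a(E^{h_i}g_i).
\end{equation}
This is the coefficient of $\xx a$ in $\chi^{h_i}\iota_2(g_i)$. It therefore lies in the ideal $(g_i,E)$ of $A$, and it equals $g_i$ when $a=0$. Note that $\psi$ does not depend on the vectors $v_i$.

\begin{proposition}\label{prop:maps}
In the situation of Theorem \ref{thm:structure}, suppose that
\[
\varphi(\psi)\,v_i=E^{h_i}g_i\qquad\text{for all }i\in I .
\]
Then $\psi$ defines a morphism of $F$-crystals $\cM\to\cO_\Delta$.
\end{proposition}

\begin{proof}
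We show by induction that $\psi Y\equiv\iota_2(\psi)\bmod E_n$. Lemma \ref{lem:universal} for the trivial cocycle gives
\[
\iota_2\bigl(D_a(E^{h_i}g_i)\bigr)=\sum_c\gamma_{ca}\,D_c(E^{h_i}g_i).
\]
By \eqref{eq:divisible}, the terms with $|c|>h_i$ are divisible by $E^{h_i+1}$. Dividing by $(\chi E)^{h_i}$ gives $\iota_2(\psi)\equiv\psi H\bmod E$, which is the case $n=1$.

Assume the claim for $n$. Then
\[
\varphi(\psi)\varphi(Y)\equiv\iota_2(\varphi(\psi))\bmod\varphi(E_n).
\]
Apply both sides to $\iota_2(v_i)$ and compare coefficients. For $|a|\le h_i$ we obtain
\[
\varphi(\psi)\,D_a^Y(v_i)\equiv D_a(E^{h_i}g_i)=E^{h_i}\psi\,e_{i,a}=\psi F\,D_a^Y(v_i)\bmod\varphi(E_n).
\]
Hence $\varphi(\psi)=\psi F$ over $(A/\varphi(E_n))[1/E]$. Over $(B/\varphi(E_n))[1/E]$ it follows that
\[
\psi Y\,\iota_2(F)=\psi F\,\varphi(Y)=\varphi(\psi)\varphi(Y)=\iota_2(\varphi(\psi))=\iota_2(\psi)\,\iota_2(F).
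\]
Cancelling $\iota_2(F)$ and applying Lemma \ref{lem:glue} gives the claim for $n+1$.

Thus $\psi Y=\iota_2(\psi)$. The congruences above are then equalities, so $\varphi(\psi)=\psi F$ as well. These are the conditions \eqref{eq:morphism}.
\end{proof}

\section{Critical points}\label{sec:critical}

Let $A$ be a chart, and let $z\in X_0$ correspond to the prime $\fp\supseteq(p,E)$ of $A$. In Definition \ref{def:critical} we may take $S$ to be the completion of $A_\fp/(p)$ and $f$ to be the image of $E$. The requirement $\dim S\ge2$ then says that $\fp$ has height at least $3$.

Any other presentation gives the same notion. Indeed, if $X_0$ is regular at $z$, then $f$ is part of a regular system of parameters, and for $\dim S\ge2$ the condition just says $h\ge p$. Otherwise, for any presentation, $S\to\widehat{\cO}_{X_0,z}$ is an isomorphism on cotangent spaces. As $S$ is formally smooth over $\mathbf F_p$, any two presentations are then isomorphic.

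\begin{lemma}\label{lem:fedder}
Suppose that $\fp$ has height at least $3$. The following are equivalent:
\begin{enumerate}
\item $z$ is $h$-critical;
\item $E^h\fp\subseteq\varphi(\fp)A$;
\item there is a $\fp A_\fp$-primary ideal $J$ of $A_\fp$ with $E^hJ\subseteq\varphi(J)A_\fp$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ideal $\varphi(\fp)A$ contains $p$, and it is $\fp$-primary because Frobenius is flat on $A/(p)$. So (2) can be checked in $S$, and it is equivalent to (1). Clearly (2) implies (3).

For the remaining implication we follow the argument of Fedder \cite{Fedder}. Let $J$ be as in (3), and denote again by $J$ the ideal it generates in $S$. Put $q_n:=1+p+\dots+p^{n-1}$. Iterating $f^hJ\subseteq J^{[p]}$ gives
\begin{equation}\label{eq:iterate}
f^{hq_n}J\subseteq J^{[p^n]}\subseteq\fm^{[p^n]}.
\end{equation}
Suppose that $g:=f^hs\notin\fm^{[p]}$ for some $s\in\fm$. If $g^{q_n}\notin\fm^{[p^n]}$, then flatness of Frobenius gives
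\[
\bigl(\fm^{[p^{n+1}]}:g^{pq_n}\bigr)=\bigl(\fm^{[p^n]}:g^{q_n}\bigr)^{[p]}\subseteq\fm^{[p]},
\]
so $g^{q_{n+1}}=g\cdot g^{pq_n}\notin\fm^{[p^{n+1}]}$. By induction, $g^{q_n}\notin\fm^{[p^n]}$ for all $n$. But $s^{q_n}\in J$ for large $n$, which contradicts \eqref{eq:iterate}.
\end{proof}

\begin{example}\label{ex:critical}
Let $s_1,\dots,s_n$ be a regular system of parameters of $S$, with $n\ge2$.
\begin{enumerate}
\item If $X$ is smooth over $\cO_K$, we may take $f=s_1^e$. Then $z$ is $h$-critical if and only if $eh\ge p$.
\item If $f=(s_1\cdots s_r)^e$, as for a strictly semistable $X$ over $\cO_K$, then $z$ is $h$-critical if and only if either $eh\ge p$, or $eh=p-1$ and $r=n$.
\item Let $p$ be odd, $n=2$ and $f=s_1^2+s_2^3$. Then $z$ is $h$-critical if and only if $6h\ge5(p-1)$. To see this, give $s_1,s_2$ the degrees $3,2$. The top degree of $S/\fm^{[p]}$ is $5(p-1)$, which proves sufficiency. If $6h<5(p-1)$, write $h=i+j$ with $2i\le p-1$ and $3j<p-1$. The monomial $s_1^{2i}s_2^{3j+1}$ then occurs in $f^hs_2$ and does not lie in $\fm^{[p]}$.
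\end{enumerate}
\end{example}

\begin{remark}\label{rem:fpt}
Let $\dim S\ge2$, and let $c$ be the $F$-pure threshold of $f$. One has $f^h\in\fm^{[p]}$ if and only if $h\ge pc$ \cite{MTW}. So $z$ is $h$-critical when $h\ge pc$. Since $f\in\fm$, it is not $h$-critical when $h<pc-1$. In particular $z$ is always $p$-critical, which is why structure equations of height at most $p$ suffice for our purposes.
\end{remark}

\section{Purity}\label{sec:purity}

We first prove the extension statement.

\begin{proof}[Proof of Theorem \ref{Main}\,(1)]
Morphisms of our crystals can be defined locally on $X$, as in the proof of Lemma \ref{lem:descent}, and objects of $\Vect^{\varphi,h}(X)$ glue. By Lemma \ref{lem:charts}, we may therefore assume that $X$ has a chart $A$.

The complement of $U_A$ has codimension at least $2$ in the regular scheme $\Spec A$, so $\Gamma(U_A,\cO)=A$. By flat base change, $\Gamma(U_B,\cO)=B$ and $\Gamma(U_{B'},\cO)=B'$. With Lemma \ref{lem:descent}, this shows that restriction is fully faithful.

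Let $\cE$ be an object of $\Vect^{\varphi,h}(X,Z)$, and put $M:=\Gamma(U_A,\cE(A))$. This is a finite reflexive $A$-module. Since $\varphi$ is flat, $\varphi^*M=\Gamma(U_A,\varphi^*\cE(A))$. So $F$ and $E^hF^{-1}$ give maps
\begin{equation}\label{eq:FV}
\varphi^*M\longrightarrow M\longrightarrow\varphi^*M
\end{equation}
whose composites in either order are multiplication by $E^h$. If $M$ is projective, then the descent datum of $\cE$ extends from $U_B$ to $\Spec B$, and Lemma \ref{lem:descent} provides the desired extension of $\cE$.

Suppose that $M$ is not projective, and let $\fp$ be minimal among the primes at which it is not free. Then $\fp$ corresponds to a point $z\in Z$. It has height at least $3$, because reflexive modules over regular local rings of dimension at most $2$ are free. The $A_\fp$-module
\[
N:=\bigoplus_{i>0}\Ext^i_{A_\fp}(M_\fp,A_\fp)
\]
is nonzero and of finite length, so its annihilator $J$ is $\fp A_\fp$-primary.

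The flat map $\varphi:A_\fp\to A_\fp$ commutes with the formation of $N$ and with annihilators. By \eqref{eq:FV}, multiplication by $E^h$ on $\varphi^*N$ factors through $N$. Therefore $E^hJ\subseteq\varphi(J)A_\fp$. By Lemma \ref{lem:fedder}, $z$ is $h$-critical, contrary to hypothesis.
\end{proof}

For the converse, we show that the inclusion just used is the only obstruction.

\begin{proposition}\label{prop:ideal}
Let $A$ be a chart for $X$, let $1\le h\le p$, and let $\fa\subseteq A$ be an ideal containing $p$ and $E$ such that $E^h\fa\subseteq\varphi(\fa)A$. Then there are an object $\cM$ of $\Vect^{\varphi,h}(X)$ and a morphism $\psi:\cM\to\cO_\Delta$ with $\psi(\cM(A))=\fa$.
\end{proposition}

\begin{proof}
Choose generators $g_1,\dots,g_m$ of $\fa$, and write
\[
E^hg_i=\sum_{l=1}^mc_{il}\,\varphi(g_l)\qquad\text{with }c_{il}\in A .
\]
We apply the results of \S\ref{sec:structure} to the set $I=I_1\sqcup I_2\sqcup I_3\sqcup I_4$, with $h_i$ and $g_i$ as follows.
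\begin{itemize}
\item $I_1=\{1,\dots,m\}$, with $h_i=h$ and $g_i$ the chosen generators.
\item $I_2$ is empty if $h<p$. If $h=p$, then $I_2=\{1',\dots,m'\}$, with $h_{i'}=1$ and $g_{i'}=0$.
\item $I_3$ is the set of pairs $\kappa=(i,a)$ with $i\in I_1\sqcup I_2$, $a$ reduced and $|a|\le h_i$. Here $h_\kappa=0$ and $g_\kappa=0$, and we write $w_{i,a}$ for the basis vector $e_{\kappa,0}$.
\item $I_4=\{1'',\dots,m''\}$, with $h_{i''}=0$ and $g_{i''}=\varphi(g_i)$.
\end{itemize}
Let $\psi$ be given by \eqref{eq:psi}. Its entries lie in $\fa$, because $\fa$ contains $p$ and $E$, and they include $g_1,\dots,g_m$. So they generate $\fa$. Moreover, $\psi$ vanishes on the blocks indexed by $I_2$ and $I_3$. By Theorem \ref{thm:structure} and Proposition \ref{prop:maps}, it suffices to find a nondegenerate family $(v_i)_{i\in I}$ with
\begin{equation}\label{eq:relations}
\varphi(\psi)\,v_i=E^{h_i}g_i\qquad(i\in I).
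\end{equation}

For $i\in I_1$ we set
\[
v_i:=\sum_{l=1}^mc_{il}\,e_{l,0}+\sum_at^a\,w_{i,a}+e_{i',0},\qquad\qquad v_{i'}:=\sum_at^a\,w_{i',a},
\]
omitting everything that involves $i'$ when $h<p$. Then \eqref{eq:relations} holds on $I_1\sqcup I_2$.

Call the basis vectors $w_{i,a}$ and $e_{i',\epsilon_l}$ \emph{pivots}. There are as many pivots as there are pairs $(i,b)$ with $i\in I_1\sqcup I_2$ and $|b|\le h_i$. Consider the square matrix whose columns are indexed by these pairs and consist of the pivot coordinates of $E^{-|b|}D_b^H(v_i)$. We claim that it is invertible.

The matrix $H$ is the identity on the blocks indexed by $I_3$. So the component of $\varphi(H)\iota_2(v_i)$ in these blocks is $\sum_a(t+Ex)^aw_{i,a}$, where only reduced $a$ occur. The corresponding component of $E^{-|b|}D_b^H(v_i)$ is therefore
\[
\sum_{a\ge b}\binom ab\,t^{a-b}\,w_{i,a}\quad\text{if $b$ is reduced},\qquad\qquad 0\quad\text{if }b=p\epsilon_j .
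\]
Thus the submatrix with rows $w_{i,a}$ and reduced columns is unitriangular. This proves the claim when $h<p$.

When $h=p$, the same formula shows that our matrix is block triangular. The other diagonal block has rows $e_{i',\epsilon_l}$ and columns $(i,p\epsilon_j)$. By \eqref{eq:x13} we have $\gamma_{\epsilon_l,0}=x_l$. So for $i\in I_1$, the component of $\varphi(H)\iota_2(v_i)$ in the blocks indexed by $I_2$ is
\[
\varphi(\chi^{-1})\,e_{i',0}+\sum_l\varphi(\chi^{-1}x_l)\,e_{i',\epsilon_l}.
\]
By Lemma \ref{lem:coefficient}, the diagonal block in question is congruent modulo $(p,E)$ to $-\delta(E)^{-1}$ times the identity. The claim follows.

It follows that the vectors $E^{-|b|}D_b^H(v_i)$ for $i\in I_1\sqcup I_2$, together with the basis vectors that are not pivots, form a basis of $A^r$. The number of non-pivots is therefore $|I_3|+|I_4|$, and they include $e_{1,0},\dots,e_{m,0}$.

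Put $v_{i''}:=e_{i,0}$, so that \eqref{eq:relations} holds on $I_4$. On each of the other $|I_3|$ non-pivots, $\varphi(\psi)$ takes a value in the ideal $(\varphi(g_1),\dots,\varphi(g_m))$. We subtract from each of them a linear combination of $e_{1,0},\dots,e_{m,0}$ so as to make this value zero. We take the resulting vectors, in any order, as the $v_\kappa$ for $\kappa\in I_3$. Then \eqref{eq:relations} holds on all of $I$.

Since $\Delta(H)=1$, the columns of $P_H$ indexed by $I_3\sqcup I_4$ are the vectors just chosen. Hence the columns of $P_H$ form a basis, and the family is nondegenerate.
\end{proof}

\begin{corollary}\label{cor:kernel}
In the situation of Proposition \ref{prop:ideal}, suppose that every prime containing $\fa$ has height at least $3$, and put $Z:=V(\fa)\subseteq X_0$. Then there is an object $\cE$ of $\Vect^{\varphi,h}(X,Z)$ such that the $A$-module $\Gamma(U_A,\cE(A))$ is not free at any point of $Z$.
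\end{corollary}

\begin{proof}
Let $\psi:\cM\to\cO_\Delta$ be as in the proposition. For every prism $A'$ over $X$, the map $\psi$ is surjective on $U_{A'}$. To see this, we first note that the formation of the zero scheme of $\psi$ commutes with base change. The quotient $A'/\psi(\cM(A'))$ is a finitely presented, hence derived $(p,I')$-complete, $A'$-module. So it remains to see that $\psi(\cM(A'))$ contains powers of $p$ and $I'$, since the zero locus modulo $(p,I')$ can be computed on a flat cover that receives a map from $A$.

Write $J:=\psi(\cM(A'))$ and $\mathfrak n:=(p,I')$. On such a cover $A''$ we have $\mathfrak nA''\subseteq JA''$, because $\fa$ contains $p$ and $E$. As $A'/\mathfrak n^2\to A''/\mathfrak n^2A''$ is faithfully flat, this gives $\mathfrak n\subseteq J+\mathfrak n^2$. By Nakayama's lemma, $\mathfrak n\subseteq J$, as required.

The kernels of $\psi$ on the $U_{A'}$ therefore form a crystal $\cE$ of vector bundles, and $\varphi^*\cE$ is the kernel of $\varphi^*\psi$. Since $\psi\circ F=\varphi^*\psi$, the map $F$ carries $\varphi^*\cE$ into $\cE$. Its cokernel there injects into its cokernel on $\cM$, so $\cE$ has height at most $h$.

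Because $\Gamma(U_A,\cO)=A$, the module $M:=\Gamma(U_A,\cE(A))$ sits in an exact sequence
\[
0\longrightarrow M\longrightarrow A^r\xrightarrow{\ \psi\ }A\longrightarrow A/\fa\longrightarrow0 .
\]
If $M$ were free at a prime $\fp\supseteq\fa$, then $A_\fp/\fa A_\fp$ would have projective dimension at most $2$. This is impossible, since $\fa A_\fp$ is a proper ideal of height at least $3$ in a regular local ring.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}\,(2)]
Let $A$ be a chart, and let $\fp$ correspond to an $h$-critical point of $Z$. Then $h\ge1$, since $\fm\not\subseteq\fm^{[p]}$. The point is also $p$-critical, since $f\in\fm$, so we may replace $h$ by $\min(h,p)$.

By Lemma \ref{lem:fedder}, Corollary \ref{cor:kernel} applies to $\fa=\fp$. Restrict the resulting $\cE$ to $\Vect^{\varphi,h}(X,Z)$. This removes a subset of codimension at least $2$ from $U_A$, so it does not change $M=\Gamma(U_A,\cE(A))$. An extension of $\cE$ to $X$ would have value $M$ on $A$. But $M$ is not projective, so there is no such extension.
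\end{proof}

\begin{proof}[Proof of Corollary \ref{MainSmooth}]
By \cite[Theorem A]{GR} and \cite{DLMS}, \'etale realization identifies $\Vect^{\varphi,h}(X,X_0)$ with the category of crystalline $\Z_p$-local systems on the generic fiber whose Hodge--Tate weights lie in $[0,h]$. If $eh\le p-1$, then no point is $h$-critical by Example \ref{ex:critical}\,(1). So (1) follows from Theorem \ref{Main}\,(1).

For (2), write $\cO_K=W[\![t_1]\!]/(E)$ with $E$ an Eisenstein polynomial of degree $e$. Lifting the given \'etale map produces a chart $A$ that is $(p,E)$-completely \'etale over $W[\![t_1]\!]\langle t_2,\dots,t_d\rangle$. Let $\fa\subseteq A$ be the radical ideal of $Z$. It contains $p$ and $t_1$. The primes containing it have height at least $3$, because $Z$ is nowhere dense in $X_0$. For $h':=\min(h,p)$ we have $eh'\ge p$, so
\[
E^{h'}\in(p,t_1^p)\subseteq\varphi(\fa)A .
\]
The local system attached to the object $\cE$ of Corollary \ref{cor:kernel} has the required properties.
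\end{proof}

\section{Remaining questions}

We close with two questions that our method does not answer.

\subsection{Purity up to isogeny}

Corollary \ref{MainSmooth}\,(2) concerns a single lattice, and other lattices in the same $\Q_p$-local system may have locally free $F$-crystals. We do not know whether, for every pair $(e,h)$ with $eh\ge p$, there is a crystalline $\Q_p$-local system with weights in $[0,h]$ none of whose lattices comes from a vector bundle. It would be enough to find an example as in Corollary \ref{MainSmooth}\,(2) whose reduction modulo $p$ is irreducible.

\subsection{Rank and geometric origin}

The examples of \S\ref{sec:purity} have large rank, since we adjoin a basis vector for every derivative of every equation. For the maximal ideal of a chart of $\Z_p[\![s]\!]$ and $h=p$, the proof of Proposition \ref{prop:ideal} gives a crystal $\cM$ of rank $6\binom{p+2}2+15$. It would be interesting to know the least possible rank. It would also be interesting to know whether, for unramified $K$, the failure of local freeness in weights $[0,p]$ already occurs in the degree $p$ cohomology of a smooth proper family.

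\end{document}
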